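\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{times,amsmath,amssymb,amsthm}
\usepackage[colorlinks=true]{hyperref}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem{claim}{Claim}
\newtheorem{corollary}{Corollary}
\newtheorem{definition}{Definition}
\newcommand{\E}{\mathbb{E}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\K}{\mathbb{K}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\bias}{bias}
\DeclareMathOperator{\corr}{corr}
\DeclareMathOperator{\Tr}{Tr}

\begin{document}
\title{Cubic Polynomials Are Harder Than Parity at Every Depth}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We improve H\aa stad's 1986 lower bound of $2^{\Omega(n^{1/(d-1)})}$ on the size of depth $d$ circuits for an explicit function, for every constant $d\geq3$. The only earlier superconstant improvement of the exponent that we know of is a recent $2^{\omega(\sqrt n)}$ bound for $d=3$ (OpenAI, 2026), where the gain grows extremely slowly. We prove the following.
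\begin{enumerate}
\item \textbf{Cubic polynomials beat parity at every depth.} For every $d\geq3$, an explicit cubic polynomial over $\F_2$ requires depth $d$ circuits of size $2^{\Omega((n\log n)^{1/(d-1)})}$. In particular, we obtain $2^{\Omega(\sqrt{n\log n})}$ at depth three. The exponent is tight for our polynomials.
\item \textbf{Restricted CNFs are signed sums of sparse CNFs.} Apply a $p$-random restriction to a width $k$ CNF, with $pk\geq1$. Except with probability $2^{1-s}$, the result is a signed sum of at most $2^{2s}$ CNFs of width $O(pk)$, each with only $2^{O(pk)}$ clauses per variable.
\end{enumerate}
The second result yields the first through a method of Alrabiah, Goodman, Mosheiff, and Ribeiro (RANDOM 2025): random low-degree polynomials extract from every small family of sources, and a large family can be handled by randomly decomposing its members into members of a small one.
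\end{abstract}

\tableofcontents

\section{Introduction}

This paper concerns one of the oldest quantitative questions in circuit complexity:
\begin{center}
\emph{How large must a depth $d$ circuit for an explicit $n$-bit function be?}
\end{center}
Here a \emph{circuit} consists of AND and OR gates of unbounded fan-in, applied to variables and their negations, and its \emph{size} is the number of gates. A function is \emph{explicit} if it can be computed in deterministic polynomial time. Following \cite{FSS84,Ajt83,Yao85}, H\aa stad settled the question for the parity function.

\setcounter{theorem}{-1}
\begin{theorem}[Parity is hard for constant depth \cite{Has86}]\label{thm:hastad}
For every fixed $d\geq2$, every depth $d$ circuit for the parity of $n$ bits has size $2^{\Omega(n^{1/(d-1)})}$.
\end{theorem}

This is tight for parity. Most functions need size $2^{\Omega(n)}$, yet for four decades no explicit function was shown to beat the exponent in Theorem~\ref{thm:hastad} by more than a constant factor. Depth three received the most attention \cite{HJP95,PPZ99,PPSZ05}, in part because strong enough bounds there imply superlinear bounds for logarithmic-depth circuits \cite{Val77}.

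In September 2026, OpenAI \cite{Ope26} gave an explicit function that needs depth three circuits of size $2^{\omega(\sqrt n)}$. The gain over $\sqrt n$ is reported to be an inverse tower function of $\log n$ \cite{Xie26}. For $d\geq4$, to our knowledge, Theorem~\ref{thm:hastad} has remained the best bound.

\subsubsection*{Lower bounds from extractors}

A depth three circuit of size $2^s$ for a balanced function $f$ makes $f$ constant on the solutions of some CNF of density about $2^{-s}$. So we would like $f$ to be a \emph{randomness extractor} for the uniform distributions on such sets: it should be nearly unbiased on each of them.

Alrabiah, Goodman, Mosheiff, and Ribeiro \cite{AGMR25} gave a two-step method for showing that a random low-degree polynomial is an extractor. First, it extracts from any \emph{small} family of sources. They prove this by applying a linear map to the source and comparing the moments of the bias with those of the uniform case, which was treated in \cite{BHL12}. Second, to handle a \emph{large} family (sumset sources, in their case), they use a random process to write each member as a mixture of members of a small family.

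\subsubsection*{Key questions}

CNFs form a very large family, and a random polynomial is not explicit. To use the method, we must therefore answer two questions.
\begin{center}
\emph{Can every CNF be decomposed into members of a small family?\\
Can a polynomial with fewer than $n$ random coefficients extract from that family?}
\end{center}
If both answers are yes, then the coefficients can be supplied as part of the input, and the resulting function is explicit.

\subsection{Our results}

\subsubsection{Cubic polynomials beat parity at every depth}

\begin{theorem}[Cubic polynomials beat parity]\label{thm:main}
There is a constant $c>0$ such that for every $d\geq3$ there are explicit cubic polynomials $f_n:\F_2^n\to\F_2$ with the following property. For all large $n$, every depth $d$ circuit computing $f_n$ has size at least
\[
2^{c(n\log n)^{1/(d-1)}}.
\]
This remains true if the output gate may be a majority gate, whose fan-in is then counted in the size.
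\end{theorem}

The polynomial is short to describe. Split part of the input into $2m$ blocks, and read the block parities as two elements $y,z\in\F_{2^m}$. Read another part as $a_0,\dots,a_{t-1}\in\F_{2^m}$. Then output
\[
\Tr\Big(y\sum_{i<t}a_iz^{2^i}\Big).
\]
This is a trilinear form, so it belongs to the class that Goldreich and Wigderson \cite{GW13} proposed as a source of stronger depth three bounds. Section~\ref{sec:tight} shows that the exponent in Theorem~\ref{thm:main} is tight for it.

We also gain a logarithmic factor when the bottom fan-in is at most $k$. The bounds of \cite{PPZ99,PPSZ05} for this model have the form $2^{\Theta(n/k)}$.

\begin{theorem}[Bounded bottom fan-in]\label{thm:width}
There are constants $c,C>0$ such that for all large $n$ and all $k$ with $C\log n\leq k\leq\sqrt n$, there is an explicit cubic polynomial on $n$ bits that is not an OR of fewer than $2^{c(n/k)\log(k/\log n)}$ CNFs of width $k$.
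\end{theorem}

For $k\geq\log^2n$, this bound is $2^{\Omega(n\log k/k)}$.

\subsubsection{Restricted CNFs are signed sums of sparse CNFs}

Let $\cR_p$ be the random restriction that leaves each variable free with probability $p$, and otherwise fixes it to a uniform bit. A \emph{signed sum} of Boolean functions is a real linear combination of them with coefficients $\pm1$. Repetitions are allowed, and the empty sum is $0$.

\begin{definition}[Sparse CNF]
For $L\geq1$, a CNF on $b$ variables is \emph{$L$-sparse} if it has width at most $27L$ and at most $2^{16L}b$ clauses.
\end{definition}

\begin{theorem}[Sparsifying switching lemma]\label{thm:switch}
Let $F$ be a CNF of width at most $k$, let $L\geq1$ and $s\geq0$, and let $0<p\leq\min\{1/2,L/k\}$. With probability at least $1-2^{1-s}$ over $\rho\sim\cR_p$, the function $F|_\rho$ is a signed sum of at most $2^{2s}$ CNFs on the free variables, each of which is $L$-sparse.
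\end{theorem}

The point is that the number of clauses per variable is \emph{singly} exponential in the width. The same proof gives the following.

\begin{corollary}[Signed sparsification]\label{cor:sparse}
For $k\geq1$ and $0<\eps\leq1/2$, every width $k$ CNF on $n$ variables is a signed sum of at most $16\cdot2^{4\eps n}$ CNFs of width at most $k$, each with at most $17(2/\eps)^{2k}n$ clauses.
\end{corollary}

The classical sparsification lemma \cite{IPZ01,CIP06} gives $(k/\eps)^{O(k)}n$ clauses. With that dependence, our argument would lose a factor $\log\log n$ inside the root in Theorem~\ref{thm:main}. On the other hand, the classical lemma is algorithmic and uses no signs, and we claim neither property.

\paragraph{Closest earlier work} The outline of our proof at depth three is that of \cite{Ope26}, which we describe following the account in \cite{Xie26}. That proof restricts a CNF at a rate beyond the range of H\aa stad's switching lemma, and bounds the cost by a reverse encoding that does not depend on the number of clauses. It then sparsifies using sunflowers, and applies moment bounds to a polynomial evaluated on a hash of the input. Our Claim~\ref{claim:mean} should be regarded as a weighted version of that restriction bound. The encoding goes back to Razborov \cite{Raz95}, and Lovett, Wu, and Zhang \cite{LWZ20} used it to count the clauses that can be violated first. Sparsifying and then counting against random quadratic polynomials is due to \cite{IPZ01}. Placing the description of a function in the input and feeding it block parities is Andreev's idea \cite{And87}.

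The main new step is the pruning rule of Claim~\ref{claim:prune}, which replaces the sunflower argument and gives the logarithmic gain. We do not use any statement of \cite{Ope26}.

\subsubsection*{Organization}

Section~\ref{sec:overview} sketches the argument, and Section~\ref{sec:prelims} collects standard facts. Section~\ref{sec:switch} proves Theorem~\ref{thm:switch} and Corollary~\ref{cor:sparse}. Section~\ref{sec:extract} builds the extractor, and Section~\ref{sec:lower} proves Theorems~\ref{thm:main} and~\ref{thm:width}. Section~\ref{sec:open} lists open problems.

\section{Overview of our techniques}\label{sec:overview}

\subsection{From a large family to a small one}

Sorting the non-solutions of $F=C_1\wedge\dots\wedge C_M$ by their first violated clause gives
\[
F=1-\sum_h(\neg C_h)\wedge C_1\wedge\dots\wedge C_{h-1}.
\]
Each summand is again a CNF, with the variables of $C_h$ fixed, so we can expand it in turn. This produces a tree of signed terms. After a $p$-random restriction with $pk=L$, the expected number of nodes at depth $u$ is $2^{O(Lu)}$. This is far too many terms. However, if we discount every step by a factor $\lambda=2^{-O(L)}$, then the discounted size $\Phi$ of the tree has expectation at most $2$.

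We now prune the tree. At each node, we look at the $\lambda^{-2}$ children with the largest values of $\Phi$. We \emph{keep} their clauses instead of expanding them. The other children are individually small, so
\[
\sum_{h\text{ not kept}}\Phi_h^2\leq\Big(\lambda\sum_h\Phi_h\Big)^2 .
\]
This is the simplest case of Stechkin's inequality from sparse approximation (see \cite{DeV98}). By induction, the pruned tree has at most $\Phi^2$ nodes, with no discount. Each term collects at most $\lambda^{-2}$ kept clauses per level, and so it is sparse.

\subsection{From a small family to a lower bound}

Consider depth three circuits of size $2^s$, where we may think of the CNFs as having width $O(s)$. We restrict so that $\Theta(m)$ variables stay free, where $m$ is a large constant times $s$. Then $L=\Theta(m^2/n)$, and a sparse CNF is described by $m2^{O(L)}\log m$ bits.

Next, we show that a quadratic polynomial with about that many random coefficients has correlation $2^{-\Omega(m)}$ with all sparse CNFs at once. The coefficients fit in the input as long as $L$ is a small constant times $\log n$. This gives $s=\Omega(\sqrt{n\log n})$. Each further layer of gates is removed by H\aa stad's switching lemma, and costs a factor $O(m)$ in the number of variables.

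\section{Preliminaries}\label{sec:prelims}

\paragraph{Notation} Logarithms are base $2$. For $f:\F_2^n\to\F_2$ and $H:\F_2^n\to\{0,1\}$, we write
\[
\bias(f)=\E_x(-1)^{f(x)},\qquad\corr(H,f)=\big|\E_xH(x)(-1)^{f(x)}\big|.
\]
The \emph{width} of a CNF is the largest number of literals in a clause. We assume that no clause mentions a variable twice. The CNF with no clauses is the constant $1$.

\paragraph{Restrictions} We write $|\rho|$ for the number of free variables of a restriction $\rho$. We say that $\rho$ \emph{satisfies} a clause if it makes some literal true, and \emph{falsifies} it if it makes every literal false. Applying $\cR_p$ and then $\cR_{p'}$ is the same as applying $\cR_{pp'}$. A uniform extension of $\rho\sim\cR_p$ is a uniform input.

\begin{lemma}[Switching lemma \cite{Has86}; see {\cite[Section 4.4]{OD14}}]\label{lem:hastad}
Let $F$ be a CNF or DNF of width at most $k$, and let $p\leq1/5$. For $\rho\sim\cR_p$, the probability that $F|_\rho$ has decision tree depth at least $u$ is at most $(5pk)^u$.
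\end{lemma}

We also use the discriminator lemma of \cite{HMPST93}, in a form that covers AND, OR, and majority gates.

\begin{lemma}[Discriminator lemma]\label{lem:disc}
Suppose that $f(x)=1$ exactly when $H_1(x)+\dots+H_S(x)\geq\tau$, for Boolean functions $H_i$ and an integer $0\leq\tau\leq S+1$. If $|\bias(f)|\leq\eps$ and $\corr(H_i,f)\leq\eps$ for all $i$, then $S\geq\frac1{4\eps}-\frac12$.
\end{lemma}
\begin{proof}
At every input, $(\sum_iH_i-\tau+\frac12)(-1)^f\leq-\frac12$. Taking expectations gives $\frac12\leq S\eps+(S+\frac12)\eps$.
\end{proof}

\section{Restricted CNFs are signed sums of sparse CNFs}\label{sec:switch}

Theorem~\ref{thm:switch} and Corollary~\ref{cor:sparse} both follow from the next lemma.

\begin{lemma}[Key lemma]\label{lem:key}
Let $F$ be a CNF of width at most $k$, and let $0<p<1$. Put
\[
\theta=\frac{2p}{1-p},\qquad B=\big\lceil16(1+\theta)^{2k}\big\rceil,
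\]
and let $w\geq1$ be an integer with $\sum_{j>w}\binom kj\theta^j\leq\frac14$. There is a nonnegative function $\Phi$ on restrictions such that:
\begin{enumerate}
\item $\E_{\rho\sim\cR_p}\Phi(\rho)\leq2$.
\item For every $\rho$, the function $F|_\rho$ is a signed sum of at most $\Phi(\rho)^2$ CNFs, each of width at most $w$ and with at most $(B+1)|\rho|$ clauses.
\end{enumerate}
\end{lemma}

\subsection{The tree of first violated clauses}

Write $F=C_1\wedge\dots\wedge C_M$ and $F_i=C_1\wedge\dots\wedge C_i$, with $F_0=1$. A \emph{node} is a pair $(\rho,i)$, with $0\leq i\leq M$, such that $\rho$ falsifies none of $C_1,\dots,C_i$.

Let $(\rho,i)$ be a node, and let $h\leq i$ be such that $\rho$ does not satisfy $C_h$. Then $C_h$ has $j(h)\geq1$ free variables. Let $\rho^h$ be the extension of $\rho$ that fixes exactly these variables so as to falsify $C_h$. If $(\rho^h,h-1)$ is a node, we call it a \emph{child} of $(\rho,i)$, and we refer to it by its index $h$. The child is \emph{narrow} if $j(h)\leq w$, and \emph{wide} otherwise. By definition,
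\begin{equation}\label{eq:first}
\text{if $h$ is a child, then $C_h$ is the first clause of $F$ that $\rho^h$ falsifies.}
\end{equation}

\begin{claim}\label{claim:expand}
Let $(\rho,i)$ be a node, let $I$ be any set of its children, and let $G=\bigwedge_{h\in I}C_h$. For every input $x$ extending $\rho$,
\[
F_i(x)=G(x)-\sum_{\text{children }h\notin I}G(x)\cdot\mathbf 1[x\text{ extends }\rho^h]\cdot F_{h-1}(x).
\]
\end{claim}
\begin{proof}
A non-solution has exactly one first violated clause, so
\[
F_i(x)=1-\sum_{h\leq i}\mathbf 1[C_h(x)=0]\,F_{h-1}(x).
\]
If $\rho$ satisfies $C_h$, then term $h$ vanishes. Otherwise, $C_h(x)=0$ exactly when $x$ extends $\rho^h$. If in addition $h$ is not a child, then $\rho^h$ falsifies an earlier clause, and the term again vanishes. So only children contribute.

Now multiply both sides by $G(x)$. The left side does not change, since $F_i$ implies $G$. The terms with $h\in I$ become zero.
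\end{proof}

Let $\lambda=\frac14(1+\theta)^{-k}$, so that $B\geq\lambda^{-2}$. Define the \emph{discounted size} of a node recursively by
\begin{equation}\label{eq:phi}
\Phi(\rho,i)=1+\lambda\sum_{\text{narrow }h}\Phi(\rho^h,h-1)+\sum_{\text{wide }h}\Phi(\rho^h,h-1).
\end{equation}
Set $\Phi(\rho)=\Phi(\rho,M)$ if $(\rho,M)$ is a node. Otherwise $F|_\rho=0$, and we set $\Phi(\rho)=0$.

\subsection{The discounted tree is small on average}

\begin{claim}\label{claim:mean}
$\E_{\rho\sim\cR_p}\Phi(\rho)\leq2$.
\end{claim}
\begin{proof}
Let $\lambda_j=\lambda$ for $j\leq w$, and $\lambda_j=1$ for $j>w$. Unrolling \eqref{eq:phi} writes $\Phi(\rho_0)$ as a sum over all downward paths
\[
(\rho_0,M)\to(\rho_1,h_1-1)\to\dots\to(\rho_u,h_u-1),\qquad u\geq0.
\]
A path contributes $\lambda_{j_1}\cdots\lambda_{j_u}$, where $j_e$ is the number of variables fixed in step $e$.

Fix $u$, the numbers $j_1,\dots,j_u$, and the last restriction $\rho_u$. We count the paths with these data, over all starting points $\rho_0$. By \eqref{eq:first}, $\rho_e$ determines $h_e$ for each $e\geq1$. The restriction $\rho_{e-1}$ is then obtained from $\rho_e$ by freeing $j_e$ variables of $C_{h_e}$. Working backwards, we find at most $\prod_e\binom k{j_e}$ paths.

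Let $\mu$ be the probability mass function of $\cR_p$. A free variable contributes a factor $p$ to $\mu$, and a fixed one contributes $(1-p)/2$. Hence $\mu(\rho_0)=\mu(\rho_u)\theta^{j_1+\dots+j_u}$. It follows that
\[
\E\,\Phi\leq\sum_{u\geq0}\sum_{\rho_u}\mu(\rho_u)\Big(\sum_{j\geq1}\lambda_j\binom kj\theta^j\Big)^u.
\]
The sum in parentheses is at most $\lambda(1+\theta)^k+\frac14=\frac12$. Therefore $\E\,\Phi\leq\sum_u2^{-u}=2$.
\end{proof}

\subsection{Pruning removes the discount}

\begin{claim}\label{claim:prune}
For every node $(\rho,i)$, the function $F_i|_\rho$ is a signed sum of at most $\Phi(\rho,i)^2$ CNFs, each of width at most $w$ and with at most $(B+1)|\rho|$ clauses.
\end{claim}
\begin{proof}
We use induction on $|\rho|$. If the node has no children, then $F_i|_\rho=1$ by Claim~\ref{claim:expand}, and we are done. This covers the case $|\rho|=0$.

Otherwise, write $\Phi_h=\Phi(\rho^h,h-1)$. Let $I$ consist of the $B$ narrow children with the largest values of $\Phi_h$, or of all narrow children if there are fewer than $B$. Apply Claim~\ref{claim:expand} with this set. For every child $h\notin I$, replace $F_{h-1}|_{\rho^h}$ by the signed sum given by induction.

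\emph{The terms are sparse.} The CNF $G|_\rho$ has at most $B$ clauses, all of width at most $w$. Every other term is the AND of $G|_\rho$, of $j=j(h)\geq1$ unit clauses expressing that $x$ extends $\rho^h$, and of one CNF from the induction. Its width is at most $w$, and its number of clauses is at most
\[
B+j+(B+1)(|\rho|-j)\leq(B+1)|\rho|.
\]

\emph{There are few terms.} Let $X$ be the sum of $\Phi_h$ over the narrow children, and let $Y$ be the sum over the wide children. A narrow child outside $I$ is no larger than any of the $B$ members of $I$, so it has $\Phi_h\leq X/B\leq\lambda^2X$. The number of terms is therefore at most
\[
1+\sum_{\text{narrow }h\notin I}\Phi_h^2+\sum_{\text{wide }h}\Phi_h^2\leq1+\lambda^2X^2+Y^2\leq(1+\lambda X+Y)^2=\Phi(\rho,i)^2.\qedhere
\]
\end{proof}

Claims~\ref{claim:mean} and~\ref{claim:prune} together prove Lemma~\ref{lem:key}. It remains to choose parameters.

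\begin{proof}[Proof of Theorem~\ref{thm:switch}]
Since $p\leq1/2$, we have $k\theta\leq4pk\leq4L$. Take $w=\lceil24L\rceil+2\leq27L$. For $j>w$,
\[
\binom kj\theta^j\leq(4eL/j)^j\leq2^{-j},
\]
and these terms sum to at most $\frac14$. Moreover, $B+1\leq16e^{8L}+2\leq2^{16L}$. So the CNFs in Lemma~\ref{lem:key} are $L$-sparse. Finally, Markov's inequality gives $\Pr[\Phi(\rho)>2^s]\leq2^{1-s}$.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:sparse}]
Apply Lemma~\ref{lem:key} with $p=1-\eps$ and $w=k$. Then $1+\theta\leq2/\eps$, so $B+1\leq17(2/\eps)^{2k}$.

The set $T$ of fixed variables has size at most $2\eps n$ with probability at least $\frac12$. Hence some $T$ of this size has $\E[\Phi\mid T]\leq4$. Summing over all assignments $\rho$ to $T$ gives $\sum_\rho\Phi(\rho)\leq4\cdot2^{2\eps n}$, and so $\sum_\rho\Phi(\rho)^2\leq16\cdot2^{4\eps n}$.

Now write $F=\sum_\rho\mathbf 1[x\text{ extends }\rho]\cdot F|_\rho$ and expand each $F|_\rho$. Each term has at most $|T|+(B+1)(n-|T|)\leq(B+1)n$ clauses.
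\end{proof}

\section{Quadratic polynomials with few coefficients extract from small families}\label{sec:extract}

Let $\K=\F_{2^m}$, identified with $\F_2^m$ by a fixed basis, and let $\Tr:\K\to\F_2$ be the trace. For $a=(a_0,\dots,a_{t-1})\in\K^t$, define
\[
Q_a(y,z)=\Tr\Big(y\sum_{i=0}^{t-1}a_iz^{2^i}\Big),\qquad y,z\in\K.
\]
This expression is $\F_2$-linear in each of $a$, $y$, and $z$. The bilinear forms $Q_a$ make up the rank-metric code of Delsarte and Gabidulin \cite{Del78,Gab85}.

\subsection{A single source}

The next lemma adapts the moment comparison of \cite{BHL12,AGMR25}. A fully random quadratic would need $\Theta(m^2)$ coefficients, which is more than $n$ at depth three. The form $Q_a$ needs only $tm$.

\begin{lemma}\label{lem:single}
Let $1\leq t\leq m/2$. For every $g:\K^2\to[-1,1]$,
\[
\Pr_{a\in\K^t}\Big[\big|\E_v\,g(v)(-1)^{Q_a(v)}\big|>2^{-m/4}\Big]\leq2^{1-tm/2}.
\]
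\end{lemma}
\begin{proof}
Expanding the moment of order $2t$ gives
\[
\E_a\Big(\E_v\,g(v)(-1)^{Q_a(v)}\Big)^{2t}=\E_{v_1,\dots,v_{2t}}\Big[\prod_jg(v_j)\cdot\E_a(-1)^{\sum_jQ_a(v_j)}\Big].
\]
The exponent on the right is linear in $a$, so the inner expectation is $0$ or $1$. Replacing $g$ by the constant $1$ can therefore only increase the right side. Thus the moment is at most $\E_a\bias(Q_a)^{2t}$.

Averaging over $y$ shows that $\bias(Q_a)=\Pr_z[\sum_ia_iz^{2^i}=0]$. If $a\neq0$, this polynomial in $z$ has at most $2^{t-1}$ roots, so $0\leq\bias(Q_a)\leq2^{-m/2}$. Also $\Pr[a=0]=2^{-tm}$. The moment is thus at most $2\cdot2^{-tm}$, and Markov's inequality finishes the proof.
\end{proof}

\subsection{All sparse CNFs at once}

We now put a linear map in front of $Q_a$. Split $x\in\F_2^{2m\ell}$ into $2m$ blocks of $\ell$ bits, and let $\Lambda(x)\in\F_2^{2m}=\K^2$ list the parities of the blocks. Our hard function is the cubic polynomial
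\[
f_{m,t,\ell}(a,x)=Q_a(\Lambda(x)),
\]
which has $tm+2m\ell$ variables. It is explicit, because a degree $m$ irreducible polynomial over $\F_2$ can be found in deterministic polynomial time \cite{Sho90}.

Let $C_0$ and $m_0$ be large absolute constants. We call $(m,t,\ell,L)$ \emph{admissible} if
\[
m\geq m_0,\qquad L\geq1,\qquad\ell\geq48,\qquad C_02^{17L}\log m\leq t\leq m/2.
\]

\begin{lemma}\label{lem:transfer}
Let $(m,t,\ell,L)$ be admissible, let $q=24/\ell$, and let $H(a,x)$ be a Boolean function. Suppose that for every $a$, with probability at least $1-\eta$ over a restriction $\rho\sim\cR_q$ of the variables $x$, the function $H(a,\cdot)|_\rho$ is a signed sum of at most $2^{m/16}$ CNFs that are $L$-sparse. Then
\[
\corr(H,f_{m,t,\ell})\leq\eta+2^{1-m/16}.
\]
\end{lemma}
\begin{proof}
Call a block \emph{dead} if $\rho$ fixes all of its variables. Call $\rho$ \emph{typical} if at most $m/8$ blocks are dead and $|\rho|\leq96m$. Blocks die independently, each with probability at most $e^{-24}$. So the first condition fails with probability at most $2^{2m}e^{-3m}\leq2^{-m}$. Since $\E|\rho|=48m$, a Chernoff bound shows that the second fails with probability at most $e^{-16m}\leq2^{-m}$.

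Fix a typical $\rho$ with $u$ dead blocks, and let $x$ be a uniform extension of $\rho$. Then $\Lambda(x)$ is uniform on a set $U\subseteq\K^2$ of density $2^{-u}$. Given a CNF $G$ on the free variables, define $g(v)=\E[G(x)\mid\Lambda(x)=v]$ for $v\in U$, and $g(v)=0$ otherwise. The function $g$ does not depend on $a$, and
\[
\E_x\,G(x)(-1)^{Q_a(\Lambda(x))}=2^u\,\E_v\,g(v)(-1)^{Q_a(v)}.
\]
By Lemma~\ref{lem:single}, except with probability $2^{1-tm/2}$ over $a$, we therefore have
\begin{equation}\label{eq:small}
\big|\E_x\,G(x)(-1)^{Q_a(\Lambda(x))}\big|\leq2^{m/8}\cdot2^{-m/4}=2^{-m/8}.
\end{equation}

There are at most $(192m+1)^{27L}$ clauses of width at most $27L$ on the free variables. So the logarithm of the number of $L$-sparse CNFs on these variables is at most
\[
96m\cdot2^{16L}\big(27L\log(192m+1)+1\big)\leq\tfrac14C_0m2^{17L}\log m\leq tm/4.
\]
By a union bound, \eqref{eq:small} holds for all of them simultaneously, except with probability $2^{1-tm/4}\leq2^{-m}$ over $a$.

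Now draw $a$ and $\rho$ independently. With probability at least $1-\eta-3\cdot2^{-m}$, the function $H(a,\cdot)|_\rho$ has a decomposition as in the hypothesis, and \eqref{eq:small} holds for every $L$-sparse CNF. It does not matter that the decomposition depends on $a$, since \eqref{eq:small} covers the whole family. In this event,
\[
\big|\E_x\,H(a,x)(-1)^{Q_a(\Lambda(x))}\big|\leq2^{m/16}\cdot2^{-m/8}=2^{-m/16},
\]
where $x$ is a uniform extension of $\rho$. Outside this event, the left side is at most $1$. Averaging over $a$ and $\rho$ gives $\corr(H,f_{m,t,\ell})\leq\eta+3\cdot2^{-m}+2^{-m/16}$, which suffices.
\end{proof}

\section{Cubic polynomials beat parity at every depth}\label{sec:lower}

\subsection{Correlation bounds}

\begin{lemma}\label{lem:corr}
Let $(m,t,\ell,L)$ be admissible. Then $\corr(H,f_{m,t,\ell})\leq2^{3-m/40}$ in each of the following cases.
\begin{enumerate}
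\item $H$ is a CNF of width at most $k$, and $\ell\geq24k/L$.
\item $H$ is computed by a circuit of depth at most $D$ and size at most $2^{m/2}$, where $D\geq2$ and $\ell\geq24(10m)^{D-1}/L$.
\end{enumerate}
\end{lemma}
\begin{proof}
Fix $a$, and let $q=24/\ell$. We verify the hypothesis of Lemma~\ref{lem:transfer} with $\eta=2^{1-m/40}+2^{-m/2}$. This is enough, since $\eta+2^{1-m/16}\leq2^{3-m/40}$.

In the first case, $q\leq\min\{1/2,L/k\}$. So we may apply Theorem~\ref{thm:switch} to $H(a,\cdot)$ with $s=m/40$.

In the second case, we sample $\rho\sim\cR_q$ in $D$ stages. The first stage has parameter $1/10$, the next $D-2$ stages have parameter $1/(10m)$, and the last has parameter
\[
p=10(10m)^{D-2}q=\frac{24(10m)^{D-1}}{\ell m}\leq\frac Lm\leq\frac12.
\]
The \emph{level} of a gate is the largest number of gates on a path from an input to it, including the gate itself. We show that after stage $i\leq D-1$, every gate of level at most $i$ has decision tree depth at most $m$, barring unlikely failures.

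A gate of level $1$ is a CNF or DNF of width $1$. By Lemma~\ref{lem:hastad}, the first stage fails for it with probability at most $2^{-m}$. Suppose that there has been no failure before stage $i\geq2$. A gate of level $i$ is then an AND or OR of decision trees of depth at most $m$, and hence a CNF or DNF of width at most $m$. By Lemma~\ref{lem:hastad}, stage $i$ fails for it with probability at most $2^{-m}$. Further restrictions never increase decision tree depth, so each gate needs to be considered only once. The total failure probability is at most $2^{m/2}\cdot2^{-m}=2^{-m/2}$.

If there is no failure, then after stage $D-1$ the output has the form $F$ or $1-F$, for a CNF $F$ of width at most $m$. Apply Theorem~\ref{thm:switch} to $F$ and the last stage, with $s=m/40$. Except with probability $2^{1-m/40}$, the restricted output is a signed sum of at most $2^{m/20}+1\leq2^{m/16}$ CNFs that are $L$-sparse. The extra term is the constant $1$.
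\end{proof}

In both cases we may take $H=1$, which gives $|\bias(f_{m,t,\ell})|\leq2^{3-m/40}$.

\subsection{Lower bounds}

In both proofs below, we take
\[
t=\lceil C_02^{17L}\log m\rceil,\qquad\ell=\lfloor n/(4m)\rfloor,
\]
and we check that $tm\leq n/2$. Then $f_{m,t,\ell}$ has at most $n$ variables. We let $f_n$ be this polynomial, padded with unused variables.

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Fix $d\geq3$, and let $n$ be large. Set
\[
m=\Big\lfloor\tfrac1{400}(n\log n)^{1/(d-1)}\Big\rfloor,\qquad L=\frac{\log m}{40}.
\]
Then $t\leq\sqrt m$, so $tm\leq m^{3/2}\leq n/2$. Also $\ell\geq n/(8m)\geq48$. Hence the parameters are admissible.

We check that $\ell\geq24(10m)^{d-2}/L$. It suffices to show that $192\cdot10^{d-2}m^{d-1}\leq nL$. For large $n$ we have $m\geq n^{1/(d-1)}$, and so $L\geq\frac{\log n}{40(d-1)}$. Since $m^{d-1}\leq400^{-(d-1)}n\log n$, we only need
\[
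7680(d-1)10^{d-2}\leq400^{d-1}.
\]
For $d=3$ this reads $153600\leq160000$. Increasing $d$ by one multiplies the left side by at most $15$ and the right side by $400$. So the inequality holds for all $d\geq3$.

Suppose that $f_n$ has a depth $d$ circuit of size at most $2^{m/50}$. Its output gate is an AND, OR, or majority of $S\leq2^{m/50}+2n$ functions. Each of these has a circuit of depth at most $d-1$ and size at most $2^{m/50}$. Fix the unused variables arbitrarily. By the second case of Lemma~\ref{lem:corr} with $D=d-1$, each of the $S$ functions has correlation at most $2^{3-m/40}$ with $f_n$. Lemma~\ref{lem:disc} now gives $S\geq2^{m/40-5}-\frac12$, which is a contradiction for large $n$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:width}]
Set
\[
L=\frac1{40}\log\frac k{\log n},\qquad m=\Big\lfloor\frac{nL}{200k}\Big\rfloor.
\]
If $C\geq2^{40}$, then $L\geq1$, and so $m\geq\sqrt n/400$. We have $t\leq2C_02^{17L}\log n\leq2C_0n^{1/4}\log n\leq m/2$ for large $n$. Also $\ell\geq\lfloor50k/L\rfloor\geq48k/L\geq48$. So the parameters are admissible, and the first case of Lemma~\ref{lem:corr} applies. Since $k=2^{40L}\log n$,
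\[
tm\leq2C_02^{17L}\log n\cdot\frac{nL}{200k}=\frac{C_0}{100}L2^{-23L}n\leq\frac n2,
\]
provided that $C$, and hence $L$, is large enough.

If $f_n$ is an OR of $S$ CNFs of width $k$, then Lemmas~\ref{lem:corr} and~\ref{lem:disc} give
\[
S\geq2^{m/40-5}-\tfrac12=2^{\Omega((n/k)\log(k/\log n))}.\qedhere
\]
\end{proof}

\subsection{The exponent is tight for our polynomials}\label{sec:tight}

\begin{lemma}
For fixed $d\geq3$, the polynomial $f_n$ of Theorem~\ref{thm:main} has depth $d$ circuits of size $2^{O((n\log n)^{1/(d-1)})}$.
\end{lemma}
\begin{proof}
Take an OR over all values $(y,z)\in\K^2$ and all vectors $\beta\in\F_2^t$ of odd parity. For each choice, check that $\Lambda(x)=(y,z)$, and that $\Tr(ya_iz^{2^i})=\beta_i$ for every $i$.

Each check of the second kind involves $m$ variables, so it is a CNF with at most $2^m$ clauses. The check of the first kind consists of $2m$ parities on $\ell=O(m^{d-2})$ variables each. By the standard construction, each such parity has a circuit of depth $d-1$ and size $2^{O(m)}$ whose output gate is an AND. Merging the AND gates gives depth $d$ and size $2^{O(m)}$.
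\end{proof}

\section{Open problems}\label{sec:open}

\begin{itemize}
\item Is there an explicit function that needs depth three circuits of size $2^{n^{1/2+\eps}}$? Our union bound stops at $L=\Theta(\log n)$, because a single function of $L$ variables already takes $2^L$ bits to describe. In particular, our bounds are far from those required in \cite{Val77}.
\item Theorem~\ref{thm:width} needs $k\geq C\log n$, because naming a variable of a sparse CNF costs about $\log n$ bits. Does a bound of $2^{\Omega(n\log k/k)}$ hold for an explicit function when $k$ is a large constant?
\item Can Corollary~\ref{cor:sparse} be made algorithmic, and can the signs be removed? Doing both would improve the sparsification lemma of \cite{IPZ01,CIP06} in its original form.
\end{itemize}

\end{document}
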